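\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\area}{\operatorname{area}}
\renewcommand{\Re}{\operatorname{Re}}

\title[A Markov theorem in the plane]{A Markov theorem for \\ simultaneous approximation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

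\begin{document}

\begin{abstract}
Given a norm $\nu$ on $\R^2$, the Lagrange spectrum $\LL_\nu$ is the set of values of $\liminf_{q\to\infty} q\min_{p\in\Z^2}\nu(q\alpha+p)^2$. It was shown recently that $\LL_\nu$ is dense in an interval and contains a Hall ray, and it was left open whether $\LL_\nu$ is itself an interval. We prove that it is not, for the Euclidean norm and for all norms sufficiently close to it. For these norms, every vector whose constant is near the supremum comes from a basis of the cubic field of discriminant $-23$. Hence the top of $\LL_\nu$ is countable and dense, and $\LL_\nu$ is not closed. We also compute $\sup\LL_\nu$ for all these norms, and show that the Davenport--Mahler constant $2/\sqrt{23}$ is not attained. The proofs rest on a dynamical statement: a diagonal orbit in the space of lattices whose limit points are all nearly critical for the star body $|x|^2|y|<1$ is asymptotic to a translate of the critical locus.
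\end{abstract}

\maketitle

\section{Introduction}

Hurwitz's theorem says that the constant $\liminf_{q\to\infty}q\langle q\alpha\rangle$ of a real number $\alpha$ is at most $1/\sqrt5$, with equality for the golden ratio. Here $\langle\cdot\rangle$ is the distance to $\Z$. Markov showed that the constant exceeds $1/3$ only for a countable family of quadratic irrationals. The set of all constants, the Lagrange spectrum, is closed and contains an interval $[0,c]$ with $c>0$, known as Hall's ray. See \cite{CF} for these facts.

Now fix a norm $\nu$ on $\R^2$, with closed unit ball $B_\nu$. For $\alpha\in\R^2$ put
\begin{equation*}
c_\nu(\alpha):=\liminf_{q\to\infty}\ q\,\min_{p\in\Z^2}\nu(q\alpha+p)^2,
\qquad \LL_\nu:=\{c_\nu(\alpha):\alpha\in\R^2\}.
\end{equation*}
We drop the subscript when $\nu$ is the standard Euclidean norm $|\cdot|$. Davenport and Mahler \cite{DM} proved that
\begin{equation*}
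\sup\LL=\kappa:=\frac{2}{\sqrt{23}}.
\end{equation*}
To our knowledge the supremum has not been found for any norm whose unit ball is not an ellipse.

Several recent results suggest that spectra in higher dimensions are simpler than in dimension one. Agin and Weiss \cite{AW} proved that the Dirichlet spectrum is an interval, for all norms. Kleinbock \cite{K} proved that the multidimensional Lagrange spectrum is dense in the interval between $0$ and its supremum. Cheung, Wang and Zhang \cite{CWZ} proved that $\LL_\nu$ has a Hall ray for every norm on $\R^2$, and noted that the analogue of the theorem of Agin and Weiss is open. This leaves two questions.
\begin{enumerate}
\item[(a)] Is $\LL_\nu$ an interval? Is it closed?
\item[(b)] Is the supremum attained, and which vectors come close to it?
\end{enumerate}
We answer both for the Euclidean norm and for all norms near it.

Let $\theta$ be the real root of $t^3=t+1$. The field $K:=\Q(\theta)\subset\R$ has discriminant $-23$ and ring of integers $\cO:=\Z[\theta]$. Fix a non-real embedding $\xi\mapsto\xi'$ of $K$, and define the countable set
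\begin{equation*}
\cP:=\big\{\alpha\in K^2:\ \Z+\Z\alpha_1+\Z\alpha_2=\lambda\cO\text{ for some }\lambda\in K^\times\big\}.
\end{equation*}
To each $\alpha\in\cP$ we attach the ellipse
\begin{equation*}
E_\alpha:=\big\{\Re\big(\zeta(\alpha'-\alpha)\big):\zeta\in\C,\ |\zeta|\le1\big\}\subset\R^2 .
\end{equation*}
All our ellipses are solid and centered at the origin. Two of them have the same \textit{shape} if one is a dilate of the other. For an ellipse $E$ put
\begin{equation*}
\mu_\nu(E):=\frac{\pi}{\min\{\area(rE): r>0,\ rE\supset B_\nu\}} .
\end{equation*}
This quantity is largest exactly when $E$ has the shape of the \textit{L\"owner ellipse} of $\nu$, the unique ellipse of least area containing $B_\nu$. We write
\begin{equation*}
\lambda_\nu:=\kappa\max_E\mu_\nu(E)=\frac{2\pi}{\sqrt{23}\,\area(\text{L\"owner ellipse of }\nu)} .
\end{equation*}
Finally, call $\nu$ \textit{$\eta$-round} if $\rho\le\nu\le(1+\eta)\rho$ for some norm $\rho$ whose unit ball is an ellipse.

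Our main result is an analogue of Markov's theorem.

\begin{thm}\label{markov}
There is an absolute constant $\eta\in(0,1)$ such that, for every $\eta$-round norm $\nu$ and every $\alpha\in\R^2$,
\begin{equation*}
c_\nu(\alpha)>(1-\eta)\lambda_\nu\quad\Longrightarrow\quad\alpha\in\cP\ \text{ and }\ c_\nu(\alpha)=\kappa\,\mu_\nu(E_\alpha).
\end{equation*}
\end{thm}

From now on $\eta$ denotes this constant. The shapes of the ellipses $E_\alpha$ turn out to be dense among all shapes, and we obtain the following.

\begin{thm}\label{spectrum}
Let $\nu$ be an $\eta$-round norm. Then:
\begin{enumerate}
\item[(i)] $\sup\LL_\nu=\lambda_\nu$.
\item[(ii)] $\LL_\nu$ meets $\big((1-\eta)\lambda_\nu,\lambda_\nu\big]$ in a countable dense subset. In particular $\LL_\nu$ is neither closed nor an interval.
\item[(iii)] $\lambda_\nu\in\LL_\nu$ if and only if the L\"owner ellipse of $\nu$ has the shape of $E_\alpha$ for some $\alpha\in\cP$.
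\end{enumerate}
\end{thm}

No $E_\alpha$ is a disc. Consequently the Euclidean plane has no counterpart of the golden ratio.

\begin{cor}\label{euclid}
Every $\alpha\in\R^2$ satisfies $c(\alpha)<2/\sqrt{23}$. In particular the inequality
\begin{equation*}
q\,|q\alpha+p|^2<\frac{2}{\sqrt{23}}
\end{equation*}
always has infinitely many solutions with $q\ge1$ and $p\in\Z^2$. All elements of $\LL$ greater than $(1-\eta)\kappa$ are algebraic. For the $\ell^s$-norm with $s$ sufficiently close to $2$, the supremum of the spectrum equals $\kappa\min\{1,2^{2/s-1}\}$ and is not attained.
\end{cor}

The same holds for a linear form in two variables. Put
\begin{equation*}
c^*_\nu(\alpha):=\liminf_{q\in\Z^2,\ |q|\to\infty}\nu(q)^2\langle\alpha\cdot q\rangle .
\end{equation*}

\begin{thm}\label{dual}
Theorems \ref{markov} and \ref{spectrum} remain true with $c^*_\nu$ in place of $c_\nu$, and with $E_\alpha$ replaced by its polar $E_\alpha^\circ=\{x\in\R^2:|x\cdot(\alpha'-\alpha)|\le1\}$.
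\end{thm}

\begin{rem}\rm
The constant $\eta$ comes from a compactness argument, and we do not compute it. Some roundness assumption is necessary. For the supremum norm $\lambda_\nu=1/\sqrt{23}$, whereas Cassels \cite{C1} showed that $\sup\LL_\nu\ge2/7$. We prove nothing about the shape of the spectrum for that norm, or in dimension three and higher.
\end{rem}

Our setting resembles that of Kleinbock and Rao \cite{KR}. They decide an extremal Diophantine question by comparing the limit points of a precompact diagonal orbit with a \textit{critical locus}. They then build the required numbers by making the orbit follow a prescribed precompact orbit along long blocks of time; see \cite{EKR} for an extension to other flows. We work with the critical locus of a non-convex body.

Let $X$ be the space of unimodular lattices in $\R^3=\R^2\times\R$. For $t\in\R$, $\beta\in\R^2$ and $h\in\GL_2(\R)$, define elements of $\SL_3(\R)$ by
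\begin{equation*}
\begin{aligned}
g_t(x,y)&:=(e^tx,e^{-2t}y),& h(x,y)&:=(hx,\,y/\det h),\\
u_\beta(x,y)&:=(x+y\beta,\,y),& v_\beta(x,y)&:=(x,\,y+\beta\cdot x).
\end{aligned}
\end{equation*}
The function $F_\nu(x,y):=\nu(x)^2|y|$ is $g_t$-invariant. For $\Lambda\in X$ put
\begin{equation*}
\begin{aligned}
m_\nu(\Lambda)&:=\inf\{F_\nu(w):0\ne w\in\Lambda\},\\
c^+_\nu(\Lambda)&:=\lim_{\delta\to0}\,\inf\{F_\nu(x,y):0\ne(x,y)\in\Lambda,\ |x|<\delta\},\\
c^-_\nu(\Lambda)&:=\lim_{\delta\to0}\,\inf\{F_\nu(x,y):0\ne(x,y)\in\Lambda,\ |y|<\delta\}.
\end{aligned}
\end{equation*}
With $\Lambda_\alpha:=u_\alpha\Z^3$ and $\Lambda^*_\alpha:=v_\alpha\Z^3$ we have
\begin{equation}\label{restatement}
c_\nu(\alpha)=c_\nu^+(\Lambda_\alpha)\quad\text{and}\quad c^*_\nu(\alpha)=c^-_\nu(\Lambda^*_\alpha).
\end{equation}
Indeed, both sides of the first equality vanish for $\alpha\in\Q^2$. For other $\alpha$, along nonzero vectors $(x,q)\in\Lambda_\alpha$ with $F_\nu$ bounded, $x\to0$ if and only if $|q|\to\infty$. The second equality is similar, the vanishing case being that of $1,\alpha_1,\alpha_2$ dependent over $\Q$.

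Identify $\R^2$ with $\C$, and consider the unimodular lattice
\begin{equation*}
\Lambda_0:=\kappa^{1/3}\{(\xi',\xi):\xi\in\cO\}.
\end{equation*}
The dynamical statement behind our results is the following.

\begin{thm}\label{main}
There is $\eta_0>0$ such that the following hold for all $\Lambda\in X$.
\begin{enumerate}
\item[(i)] If $c^+(\Lambda)>\kappa-\eta_0$, then $\Lambda=v_\beta h\Lambda_0$ for some $\beta\in\R^2$ and $h\in\GL_2(\R)$.
\item[(ii)] If $c^-(\Lambda)>\kappa-\eta_0$, then $\Lambda=u_\beta h\Lambda_0$ for some $\beta\in\R^2$ and $h\in\GL_2(\R)$.
\item[(iii)] If $m(\Lambda)>\kappa-\eta_0$, then $\Lambda=h\Lambda_0$ for some $h\in\GL_2(\R)$.
\end{enumerate}
\end{thm}

\begin{rem}\rm
In \cite{KR} an orbit may leave the prescribed orbit and return to it infinitely often, and this produces sets of full dimension. Theorem \ref{main} says that near the critical value such departures are too costly. One may still prescribe an initial block, which moves the limit set by an element $h$. This accounts for both the countability and the density in Theorem \ref{spectrum}.
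\end{rem}

The renormalization used for Theorem \ref{main} is the classical isolation argument of Davenport--Rogers \cite{DR} and Cassels--Swinnerton-Dyer \cite{CSD}. In our case the minimum $\kappa$ is known not to be isolated \cite{DR}. Part (iii) shows that the deformations $h\Lambda_0$ are the only reason for this, and parts (i) and (ii) are the one-sided forms needed for Diophantine approximation.

\smallskip
The plan is as follows. In \S\ref{locus} we recall Davenport's description of the critical locus and compute the effect of deforming it. In \S\ref{cubic} we determine the vectors whose orbits are asymptotic to a translate of the locus, and show that the translates which occur are dense. The theorems are proved in \S\ref{scarcity}, and the last section lists some questions.

\section{The critical locus and its deformations}\label{locus}

The elements $h\in\GL_2(\R)$ commute with $g_t$, which is itself the element $e^tI$. They normalize the groups $\{u_\beta\}$ and $\{v_\beta\}$. Also
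\begin{equation}\label{commutator}
g_tu_\beta g_{-t}=u_{e^{3t}\beta}\quad\text{and}\quad g_tv_\beta g_{-t}=v_{e^{-3t}\beta}.
\end{equation}
By block Gaussian elimination, each of the maps sending $(\beta,h,\gamma)$ to
\begin{equation}\label{coordinates}
v_\gamma hu_\beta,\qquad u_\beta hv_\gamma,\qquad u_\beta v_\gamma h
\end{equation}
is a diffeomorphism onto an open neighborhood of the identity in $\SL_3(\R)$.

Let $S\subset\GL_2(\R)$ be the group of conformal maps, reflections included. It preserves $F$. Define the \textit{critical locus}
\begin{equation*}
\cL:=S\Lambda_0 .
\end{equation*}
Since $|\theta'|^2\theta=1$, multiplication by $\theta'$ is an element of $S$ that fixes $\Lambda_0$, and it generates a cocompact subgroup of $S$. So $\cL$ is compact and $g_t$-invariant. On the vector of $\Lambda_0$ given by $\xi$, the function $F$ takes the value $\kappa|N_{K/\Q}(\xi)|$. Hence $m=\kappa$ on $\cL$.

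We use the following classical theorem.

\begin{thm}[Davenport \cite{D}; see also \cite{M} and \cite{C2}, Chapter X, \S3]\label{davenport}
Every $\Lambda\in X$ satisfies $m(\Lambda)\le\kappa$. If $m(\Lambda)=\kappa$ and $F(w)=\kappa$ for some $w\in\Lambda$, then $\Lambda\in\cL$.
\end{thm}

The theorem is usually stated with the full group of linear automorphisms of $F$. That group is generated by $S$ and $-I_3$, and $-I_3$ fixes every lattice.

The vectors on which the minimum is attained point in all directions.

\begin{lem}\label{units}
Every $z\in\cL$ contains vectors $(x_k,y_k)$, $k\in\Z$, with $F(x_k,y_k)=\kappa$ and the following properties.
\begin{enumerate}
\item[(a)] All the $y_k$ have the same sign.
\item[(b)] As $k\to+\infty$ we have $x_k\to0$ and $|y_k|\to\infty$. As $k\to-\infty$ we have $|x_k|\to\infty$ and $y_k\to0$.
\item[(c)] Every unit vector is a limit point of $x_k/|x_k|$, both as $k\to+\infty$ and as $k\to-\infty$.
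\end{enumerate}
\end{lem}

\begin{proof}
These properties are preserved by $S$, so we may take $z=\Lambda_0$. Put $(x_k,y_k):=\kappa^{1/3}(\theta'^{\,k},\theta^k)$. Since $\theta>1$, (a) and (b) are clear. For (c) it suffices that $\theta'/|\theta'|$ is not a root of unity. If it were, some $\theta'^{\,k}$ with $k\ge1$ would be real. Then $\theta^k$ would have two equal conjugates, and so would be rational. This is impossible for a unit greater than $1$.
\end{proof}

It follows that every shear of a critical lattice, however small, lowers the minimum.

\begin{prop}\label{shear}
If $z\in\cL$ and $\beta\ne0$, then $m(u_\beta z)<\kappa$ and $m(v_\beta z)<\kappa$.
\end{prop}

\begin{proof}
Take the vectors of Lemma \ref{units}. Changing all their signs if necessary, assume $y_k>0$. Let $k\to-\infty$ along a sequence with $x_k/|x_k|\to-\beta/|\beta|$. Then
\begin{equation*}
|x_k+y_k\beta|^2-|x_k|^2=y_k\big(2\beta\cdot x_k+y_k|\beta|^2\big)
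\end{equation*}
is eventually negative, because $\beta\cdot x_k\to-\infty$ and $y_k\to0$. Thus $F\big(u_\beta(x_k,y_k)\big)<\kappa$.

Next let $k\to+\infty$ along a sequence with the same limiting direction. Eventually $-y_k<\beta\cdot x_k<0$, and so $F\big(v_\beta(x_k,y_k)\big)<\kappa$.
\end{proof}

The remaining deformations can be computed exactly. Let $D$ be the closed unit disc.

\begin{prop}\label{values}
For every norm $\nu$, every $h\in\GL_2(\R)$ and every $\beta\in\R^2$,
\begin{equation*}
m_\nu(h\Lambda_0)=c_\nu^+(v_\beta h\Lambda_0)=c^-_\nu(u_\beta h\Lambda_0)=\kappa\,\mu_\nu(hD).
\end{equation*}
The function $h\mapsto\kappa\,\mu_\nu(hD)$ is continuous, and its range is $(0,\lambda_\nu]$.
\end{prop}

\begin{proof}
The ellipse $r\,hD$ contains $B_\nu$ if and only if $r\,\nu(hx)\ge1$ whenever $|x|=1$. Its area is $\pi r^2|\det h|$. Therefore
\begin{equation}\label{mu}
\mu_\nu(hD)=\min_{|x|=1}\frac{\nu(hx)^2}{|\det h|}.
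\end{equation}
This is continuous and positive, and it tends to $0$ along $h=\operatorname{diag}(r,1/r)$ as $r\to0$. Every ellipse is $hD$ for some $h$ in the connected group $\{\det h>0\}$. This gives the last assertion.

For a nonzero $(x,y)\in\Lambda_0$ we have
\begin{equation*}
F_\nu\big(h(x,y)\big)=\frac{\nu(hx)^2}{|\det h|\,|x|^2}\,F(x,y)\ \ge\ \kappa\,\mu_\nu(hD).
\end{equation*}
By Lemma \ref{units} this bound is approached both along vectors with $x\to0$ and along vectors with $y\to0$. Hence $m_\nu$, $c_\nu^+$ and $c_\nu^-$ all equal $\kappa\,\mu_\nu(hD)$ at $h\Lambda_0$.

The lower bound also shows that $|y|\to\infty$ as $x\to0$ along nonzero vectors of $h\Lambda_0$. The map $v_\beta$ keeps $x$ and multiplies $F_\nu$ by $|y+\beta\cdot x|/|y|$, which then tends to $1$. So $v_\beta$ does not change $c_\nu^+$. Likewise $|x|\to\infty$ as $y\to0$. The map $u_\beta$ keeps $y$ and multiplies $F_\nu$ by $\nu(x+y\beta)^2/\nu(x)^2\to1$, so it does not change $c_\nu^-$.
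\end{proof}

\section{Cubic vectors and their limit sets}\label{cubic}

By \eqref{commutator}, the forward orbit of $v_\beta h\Lambda_0$ is asymptotic to the compact set $h\cL$. We now find the lattices $\Lambda_\alpha$ of this form. Computations with traces of the kind below are classical in this subject; see \cite{C1, A}.

If $\alpha\in\cP$, then $1,\alpha_1,\alpha_2$ is a basis of $K$ over $\Q$. So the three conjugates of $(1,\alpha)$ are linearly independent over $\C$. It follows that the real and imaginary parts of $\alpha'-\alpha$ are independent over $\R$. In particular $E_\alpha$ is a genuine ellipse.

\begin{prop}\label{identify}
Let $\alpha\in\R^2$.
\begin{enumerate}
\item[(i)] $\Lambda_\alpha=v_\beta h\Lambda_0$ for some $\beta$ and $h$ if and only if $\alpha\in\cP$. In that case $c_\nu(\alpha)=\kappa\,\mu_\nu(E_\alpha)$ for every norm $\nu$.
\item[(ii)] $\Lambda^*_\alpha=u_\beta h\Lambda_0$ for some $\beta$ and $h$ if and only if $\alpha\in\cP$. In that case $c^*_\nu(\alpha)=\kappa\,\mu_\nu(E^\circ_\alpha)$ for every norm $\nu$.
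\end{enumerate}
\end{prop}

\begin{proof}
We begin with an observation. Let $A:\C\to\R^2$ be an invertible real linear map, let $\sigma\in K^\times$, and suppose that the lattice
\begin{equation}\label{module}
\{(A\xi',\xi):\xi\in\sigma\cO\}
\end{equation}
is unimodular. It is the image of $\Lambda_0$ under a map $(x,y)\mapsto(hx,by)$, where $hD$ has the shape of $AD$. Unimodularity gives $b=\pm1/\det h$. Replacing $(h,b)$ by $(-h,-b)$ changes neither the lattice nor $\det h$. So \eqref{module} equals $h\Lambda_0$ for some $h$ such that $hD$ has the shape of $AD$.

(i) The dual of $\cO$ under the trace form is $(3\theta^2-1)^{-1}\cO$. Let $\alpha\in\cP$. Then the dual of $\Z+\Z\alpha_1+\Z\alpha_2$ is $\sigma\cO$ for some $\sigma\in K^\times$. As $\xi$ runs over $\sigma\cO$, the integers
\begin{equation*}
q=\Tr\xi,\qquad p_i=-\Tr(\xi\alpha_i)\quad(i=1,2)
\end{equation*}
run over all of $\Z^3$. With $A\zeta:=2\Re\big(\zeta(\alpha-\alpha')\big)$ we have
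\begin{equation*}
q\alpha+p=A\xi',\qquad q=\xi+2\Re\xi' .
\end{equation*}
Choose $\beta$ so that $\beta\cdot A\zeta=2\Re\zeta$ for all $\zeta$. Then $\Lambda_\alpha$ is the image of \eqref{module} under $v_\beta$. Since $AD=2E_\alpha$, the formula for $c_\nu(\alpha)$ follows from \eqref{restatement} and Proposition \ref{values}.

Conversely, suppose that $\Lambda_\alpha=v_\beta h\Lambda_0$. Then $T:=u_{-\alpha}v_\beta h$ maps $\Lambda_0$ onto $\Z^3$. The resulting isomorphism $\cO\to\Z^3$ has the form
\begin{equation*}
\xi\mapsto\big(\Tr(\xi\omega_1),\Tr(\xi\omega_2),\Tr(\xi\omega_0)\big),
\end{equation*}
where $\omega_0,\omega_1,\omega_2$ is a basis of $(3\theta^2-1)^{-1}\cO$. Since $\Tr(\xi\omega)=\xi\omega+2\Re(\xi'\omega')$, the map $T$ sends the axis $\{x=0\}$ to $\R(\omega_1,\omega_2,\omega_0)$. On the other hand $v_\beta h$ preserves this axis, and $u_{-\alpha}$ sends it to $\R(-\alpha,1)$. Hence $\alpha_i=-\omega_i/\omega_0$, and $\alpha\in\cP$.

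(ii) Suppose that $\Lambda^*_\alpha=u_\beta h\Lambda_0$. Comparing last coordinates shows that $\Z+\Z\alpha_1+\Z\alpha_2$ is a real multiple of $\cO$. The multiplier lies in $K$ because the group contains $1$. So $\alpha\in\cP$.

Conversely, let $\alpha\in\cP$. The vectors of $\Lambda^*_\alpha$ are $(q,\xi)$, where $\xi=p+\alpha\cdot q$ runs over a module $\lambda\cO$. We have $\xi'-\xi=q\cdot(\alpha'-\alpha)$. Let $A$ be the inverse of the map $x\mapsto x\cdot(\alpha'-\alpha)$ from $\R^2$ to $\C$. Then $q=A\xi'-\xi A(1)$, so $\Lambda^*_\alpha$ is the image of \eqref{module}, with $\sigma=\lambda$, under $u_{-A(1)}$. Since $AD=E_\alpha^\circ$, we conclude as in (i).
\end{proof}

Next we prescribe the limit set approximately, by choosing the initial block of the orbit. This is the argument by which density is proved in \cite{K}. It uses the equidistribution of expanding horospheres \cite[Proposition 2.2.1]{KM}, of which we need only one consequence: every nonempty open subset of $X$ contains $g_t\Lambda_\alpha$ for some $t>0$ and $\alpha\in\R^2$.

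\begin{prop}\label{dense}
The shapes of the ellipses $E_\alpha$, $\alpha\in\cP$, are dense among all shapes. The same holds for their polars.
\end{prop}

\begin{proof}
Let $N\subset\GL_2(\R)$ be nonempty and open. By \eqref{coordinates}, the lattices $u_\beta v_\gamma h\Lambda_0$ with $\beta,\gamma\in\R^2$ and $h\in N$ form an open subset of $X$. So $g_t\Lambda_{\tilde\alpha}=u_\beta v_\gamma h\Lambda_0$ for some $t$, $\tilde\alpha$, $\beta$, $\gamma$ and $h\in N$. Put $\alpha:=\tilde\alpha-e^{-3t}\beta$. By \eqref{commutator},
\begin{equation*}
\Lambda_\alpha=v_{e^{3t}\gamma}\,(e^{-t}h)\Lambda_0 .
\end{equation*}
Propositions \ref{identify} and \ref{values} now give $\alpha\in\cP$ and $\mu_\nu(E_\alpha)=\mu_\nu(hD)$ for every norm $\nu$. Take $B_\nu=E_\alpha$. Then some dilate of $hD$ contains $E_\alpha$ and has the same area, so the two ellipses have the same shape. The last assertion holds because polarity is a homeomorphism of the space of shapes.
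\end{proof}

One shape, however, never occurs.

\begin{lem}\label{nodisc}
For $\alpha\in\cP$, the ellipse $E_\alpha$ is not a disc.
\end{lem}

\begin{proof}
If it were, the real and imaginary parts of $\alpha'-\alpha$ would be orthogonal and of equal length. That is,
\begin{equation*}
(\alpha_1'-\alpha_1)^2+(\alpha_2'-\alpha_2)^2=0 .
\end{equation*}
Since $\alpha_1'\ne\alpha_1$, the Galois closure of $K$ would contain $\sqrt{-1}$. But its Galois group is the symmetric group on three letters, so its only quadratic subfield is $\Q(\sqrt{-23})$.
\end{proof}

\section{A scarcity of orbits with nearly critical limit points}\label{scarcity}

The following lemma passes from asymptotic bounds to bounds on limit lattices.

\begin{lem}\label{limit}
Let $\Lambda_k\in X$, $\delta_k\to\infty$ and $a_k\to a>0$. Suppose that $F(x,y)\ge a_k$ for all nonzero $(x,y)\in\Lambda_k$ with $|x|<\delta_k$. Then $(\Lambda_k)$ is precompact, and each of its limit points $\Lambda$ satisfies $m(\Lambda)\ge a$. The same holds with $|y|<\delta_k$ in place of $|x|<\delta_k$.
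\end{lem}

\begin{proof}
The hypothesis applies to any bounded sequence of nonzero vectors $w_k\in\Lambda_k$, once $k$ is large. So no such sequence has a subsequence tending to $0$, and Mahler's criterion gives precompactness. Every nonzero vector of a limit point is a subsequential limit of such a sequence, and $F$ is continuous.
\end{proof}

In particular
\begin{equation}\label{upper}
c^\pm(\Lambda)\le\kappa\quad\text{for all }\Lambda\in X.
\end{equation}
Otherwise the lemma, applied to $g_{\pm k}\Lambda$, would give a lattice with $m>\kappa$, contrary to Theorem \ref{davenport}.

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to find a constant for each of the three parts.

(i) Let $W$ be the set of lattices $v_\beta h\Lambda_0$. It is $g_t$-invariant and contains $v_\beta hz$ for all $z\in\cL$. If the assertion fails, there are $\Lambda_k\notin W$ with $c^+(\Lambda_k)>\kappa-1/k$. Choose $\delta_k>0$ such that
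\begin{equation}\label{window}
F(x,y)>\kappa-1/k\quad\text{for all nonzero }(x,y)\in\Lambda_k\text{ with }|x|<\delta_k .
\end{equation}
By \eqref{upper} there is a nonzero $w_k=(x_k,y_k)\in\Lambda_k$ with $|x_k|<\delta_k/k$ and $F(w_k)<\kappa+1/k$. For $k\ge3$ we have $F(w_k)>0$, so $x_k\ne0$.

Replace $\Lambda_k$, $w_k$ and $\delta_k$ by $g_t\Lambda_k$, $g_tw_k$ and $e^t\delta_k$, where $e^t|x_k|=1$. This preserves \eqref{window} and the condition $\Lambda_k\notin W$. We now have
\begin{equation*}
\delta_k>k,\qquad |x_k|=1,\qquad |y_k|\to\kappa .
\end{equation*}
By Lemma \ref{limit} we may pass to a subsequence along which $\Lambda_k\to z$ and $w_k\to w\in z$. Then $m(z)\ge\kappa$ and $F(w)=\kappa$. Theorem \ref{davenport} gives $z\in\cL$.

Using \eqref{coordinates}, write for large $k$
\begin{equation}\label{local}
\Lambda_k=v_{\gamma_k}h_ku_{\beta_k}z,\qquad\beta_k,\gamma_k\to0,\quad h_k\to I .
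\end{equation}
We have $\beta_k\ne0$, because $\Lambda_k\notin W$. Define $s_k$ by $e^{3s_k}|\beta_k|=1$, so that $s_k\to+\infty$. By \eqref{commutator},
\begin{equation*}
g_{s_k}\Lambda_k=v_{e^{-3s_k}\gamma_k}\,h_k\,u_{\beta_k/|\beta_k|}\,g_{s_k}z .
\end{equation*}
The locus $\cL$ is compact and invariant. So along a further subsequence these lattices converge to $u_\beta\tilde z$, with $|\beta|=1$ and $\tilde z\in\cL$.

On the other hand, $g_{s_k}\Lambda_k$ satisfies \eqref{window} with $\delta_k$ replaced by the larger number $e^{s_k}\delta_k$. Lemma \ref{limit} therefore gives $m(u_\beta\tilde z)\ge\kappa$. This contradicts Proposition \ref{shear}.

(ii) We repeat the argument with time reversed. Suppose that $\Lambda_k$ is not of the form $u_\beta h\Lambda_0$ and that $c^-(\Lambda_k)>\kappa-1/k$. Then \eqref{window} holds with $|y|<\delta_k$ in place of $|x|<\delta_k$. Choose $w_k$ with $|y_k|<\delta_k/k$ and $F(w_k)<\kappa+1/k$, and use the flow to arrange that $|y_k|=1$. As before, $\Lambda_k\to z\in\cL$ along a subsequence.

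Write $\Lambda_k=u_{\beta_k}h_kv_{\gamma_k}z$ with $\beta_k,\gamma_k\to0$ and $h_k\to I$. Now $\gamma_k\ne0$. If $e^{3s_k}|\gamma_k|=1$, a subsequence of $g_{-s_k}\Lambda_k$ converges to $v_\gamma\tilde z$, with $|\gamma|=1$ and $\tilde z\in\cL$. The map $g_{-s_k}$ enlarges the region $|y|<\delta_k$. So Lemma \ref{limit} gives $m(v_\gamma\tilde z)\ge\kappa$, again contradicting Proposition \ref{shear}.

(iii) Suppose that $m(\Lambda_k)>\kappa-1/k$ and that $\Lambda_k$ is not of the form $h\Lambda_0$. Then \eqref{window} holds for every $\delta_k$, and we reach \eqref{local} as in (i). If $\beta_k\ne0$ for infinitely many $k$, we conclude as in (i). Otherwise $\beta_k=0$ and $\gamma_k\neq0$ for large $k$. With $e^{3s_k}|\gamma_k|=1$ we have
\begin{equation*}
g_{-s_k}\Lambda_k=v_{\gamma_k/|\gamma_k|}\,h_k\,g_{-s_k}z,
\end{equation*}
and we conclude as in (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{markov}]
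Choose $\eta\in(0,1)$ so small that
\begin{equation*}
(1-\eta)(1+\eta)^{-2}\kappa>\kappa-\eta_0 .
\end{equation*}
Let $\rho\le\nu\le(1+\eta)\rho$, where $\rho(x)^2=a|h_0x|^2$ with $a>0$ and $\det h_0=1$. The ellipse $B_\rho$ contains $B_\nu$ and has area $\pi/a$. Hence $\kappa a\le\lambda_\nu$. By \eqref{restatement},
\begin{equation*}
c_\nu(\alpha)\le(1+\eta)^2a\,c^+(h_0\Lambda_\alpha)\le(1+\eta)^2\,\frac{\lambda_\nu}{\kappa}\,c^+(h_0\Lambda_\alpha).
\end{equation*}
So $c_\nu(\alpha)>(1-\eta)\lambda_\nu$ implies $c^+(h_0\Lambda_\alpha)>\kappa-\eta_0$. By Theorem \ref{main}(i), the lattice $h_0\Lambda_\alpha$ has the form $v_\beta h\Lambda_0$. Since $h_0$ normalizes $\{v_\beta\}$, so does $\Lambda_\alpha$. Now apply Proposition \ref{identify}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{spectrum}]
Put
\begin{equation*}
\LL'_\nu:=\{\kappa\,\mu_\nu(E_\alpha):\alpha\in\cP\}.
\end{equation*}
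This set is countable, and it lies in $\LL_\nu$ by Proposition \ref{identify}. By Propositions \ref{values} and \ref{dense} it is a dense subset of $(0,\lambda_\nu]$. By Theorem \ref{markov}, every element of $\LL_\nu$ greater than $(1-\eta)\lambda_\nu$ belongs to $\LL'_\nu$. This proves (i) and (ii). Part (iii) follows from the uniqueness of the L\"owner ellipse.
\end{proof}

\begin{proof}[Proof of Corollary \ref{euclid}]
The $\ell^s$-norm is $\eta$-round as soon as $2^{|1/2-1/s|}\le1+\eta$. Its L\"owner ellipse is invariant under rotation by a right angle, so it is a disc. The radius of this disc is $\max\{1,2^{1/2-1/s}\}$, which gives the stated value of $\lambda_\nu$. By Lemma \ref{nodisc} and Theorem \ref{spectrum}(iii), the value is not attained. The case $s=2$ gives $c(\alpha)<\kappa$ for all $\alpha$.

Finally, by \eqref{mu}, $\mu(E_\alpha)$ is the ratio of the minor axis of $E_\alpha$ to its major axis. This ratio is algebraic, since $\alpha'-\alpha$ has algebraic coordinates.
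\end{proof}

\begin{proof}[Proof of Theorem \ref{dual}]
The proofs of Theorems \ref{markov} and \ref{spectrum} apply word for word with $\Lambda^*_\alpha$, $c^-$, $u_\beta$ and $E^\circ_\alpha$ in place of $\Lambda_\alpha$, $c^+$, $v_\beta$ and $E_\alpha$. One uses part (ii) of Theorem \ref{main} and of Proposition \ref{identify} instead of part (i).
\end{proof}

\begin{rem}\rm
If the forward orbit of $\Lambda_\alpha$ has a limit point on $\cL$, then $c(\alpha)\le\kappa-\eta_0$. Indeed, otherwise $\Lambda_\alpha=v_\beta h\Lambda_0$ with $\alpha\in\cP$, so all limit points lie in $h\cL$. On that set $m=\kappa\,\mu(E_\alpha)<\kappa$, by Proposition \ref{values} and Lemma \ref{nodisc}. Thus a vector whose orbit accumulates on the critical locus is a definite distance from being extremal.
\end{rem}

\begin{rem}\rm
By Proposition \ref{values}, the Markov spectrum $\{m_\nu(\Lambda):\Lambda\in X\}$ contains $(0,\lambda_\nu]$. So for $\eta$-round $\nu$ there is a whole interval of Markov values of which only countably many are Lagrange values.
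\end{rem}

\section{Further questions on the top of the spectrum}

For the Euclidean norm, Theorem \ref{spectrum} and \cite{CWZ} show that there is a smallest number $c_\infty$ such that $\LL\cap(c_\infty,\infty)$ is countable, and that $0<c_\infty<\kappa$. It plays the role of Markov's constant $1/3$. We leave the following problems open.
\begin{enumerate}
\item[(c)] What is $c_\infty$, and what is the best constant $\eta_0$ in Theorem \ref{main}?
\item[(d)] For which $s$ does Corollary \ref{euclid} give the correct constant for the $\ell^s$-norm?
\item[(e)] Is there a norm, in any dimension $d\ge2$, whose Lagrange spectrum is an interval?
\end{enumerate}
The proof of Theorem \ref{main} has two inputs: a description of the critical lattices on which the minimum is attained, and the fact that shearing them lowers the minimum. In higher dimensions the first input is not available. For the supremum norm on $\R^2$ it would include the determination of the simultaneous approximation constant, which is conjectured to be $2/7$.

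\end{document}
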